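\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\CO}{\mathcal O}\newcommand{\CS}{\mathcal S}\newcommand{\CC}{\mathcal C}
\newcommand{\CW}{\mathcal W}\newcommand{\CU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}\newcommand{\fu}{\mathfrak u}\newcommand{\fz}{\mathfrak z}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Kl}{\mathrm{Kl}}\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\Int}{\mathrm{Int}}
\newcommand{\hgt}{\operatorname{ht}}\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ov}{\overline}\newcommand{\bc}{\mathbf c}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
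\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal Exponents for Kloosterman Sums on Split Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\eta$ be the optimal power saving for the Kloosterman sums attached to the longest Weyl element of a split group over a $p$-adic field $F$. For an almost simple group with Coxeter number $h$, we prove that $\eta=\frac{3}{2h}+O(h^{-2}\log h)$, for every $p$ and at every level. We then determine $\eta$ exactly for $\Sp_4$, $\SL_4$ and $G_2$. It is not a function of the root system alone: on $G_2$ it equals $17/96$ if $21$ is a square in $F$, and $3/16$ otherwise. The proof relates $\eta$ to the singularities of the Pl\"ucker coordinates on the centralizer of a regular nilpotent element.
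\end{abstract}

\subjclass[2020]{Primary: 11L05; Secondary: 22E35, 22E50}
\keywords{Kloosterman sums, stationary phase, Pl\"ucker coordinates}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection{Kloosterman sums}

The strength of many applications of the Kuznetsov formula depends on the cancellation in Kloosterman sums. For the longest Weyl element, some cancellation is now known on every split group. This paper asks how much there is.

Throughout, $F$ is a $p$-adic field, $\CO$ is its valuation ring, $\fp=\varpi\CO$ is the maximal ideal and $q=|\CO/\fp|$. Let $G$ be a split, simply connected, almost simple group over $F$, with Borel subgroup $B=AN$, positive roots $\Phi^+$, simple roots $\Delta=\{\alpha_1,\dots,\alpha_m\}$ and fundamental weights $\omega_1,\dots,\omega_m$. Choose a representative $\dot w_0$ of the longest Weyl element, a generic character $\psi$ of $N$, and an open compact subgroup $K$ with $\psi|_{N\cap K}=1$. For $t\in A$, put
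\[
\Kl(t)=\sum_{n_1\dot w_0tn_2\,\in\,(N\cap K)\backslash(N\dot w_0tN\cap K)/(N\cap K)}\psi(n_1)\psi(n_2).
\]
Write $|\omega_i(t)|=q^{-r_i}$, so that the modulus character of $B$ satisfies $\delta^{-1/2}(t)=q^{\sum r_i}$. By D\k{a}browski and Reeder \cite{DR98}, this is the trivial bound for $\Kl(t)$, up to a polynomial in the $r_i$.

\begin{defn}
The \emph{optimal saving} $\eta(G)$ is the supremum of the real numbers $\eta$ such that
\begin{equation}\label{eq:saving}
|\Kl(t)|\ll q^{(1-\eta)\sum r_i},\qquad t\in A.
\end{equation}
The implied constant may depend on everything except $t$.
\end{defn}

Thus $\Kl$ has a nontrivial bound in the sense of \cite{CCL26} exactly when $\eta(G)>0$. The notation omits $F$, $K$, $\psi$ and $\dot w_0$; our results hold for all choices of these.

\begin{example}
For $G=\SL_2$, the bound of Weil and the evaluation of Sali\'e give $\eta(G)=1/2$.
\end{example}

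In higher rank, Stevens \cite{Ste87} obtained power savings on $\GL_3$, which D\k{a}browski and Fisher \cite{DF97} sharpened by $p$-adic stationary phase. Man \cite{Man22} treated $\Sp_4$. On $\GL_n$, Blomer and Man \cite{BM24} and Linn \cite{Lin24} obtained savings of order $n^{-2}$, uniformly in $p$.

For general $G$, Cai, Liu, Yang and Yang \cite{CLYY26} showed that $\eta(G)>0$ follows from a power saving in the size of certain Pl\"ucker-constrained sets, when $K$ is a deep principal congruence subgroup and $p$ does not divide the determinant of the Cartan matrix. They carried out the count for $\SL_3$, $\Sp_4$, $\SL_4$ and $G_2$. Cai, Chai, Liu and Yang \cite{CCLY26} then proved that $\eta(G)>0$ for all $G$ and all levels. Their count saves an exponent of order $h^{-2}$, where $h$ is the Coxeter number, and the passage to Kloosterman sums reduces this further.

\subsubsection{Main results}

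Put $\ell=|\Phi^+|$ and $H=\sum_{\gamma\in\Phi^+}\hgt(\gamma)$. The ratio $2H/\ell$ equals $\frac23(h+1)$ in the simply laced types, $\frac23h+1-\frac1{3m}$ in types $B_m$ and $C_m$, $\frac{55}6$ in type $F_4$, and $\frac{16}3$ in type $G_2$. Hence
\begin{equation}\label{eq:ratio}
\tfrac23(h+1)\le 2H/\ell\le\tfrac23(h+2).
\end{equation}

\begin{thm}[Section \ref{sec:conclusion}]\label{thm:main}
We have $\eta(G)>0$, and there is an absolute constant $C$ such that
\[
\frac{2H}{\ell}\le\frac1{\eta(G)}\le\frac{2H}{\ell}+C\log h .
\]
In particular,
\[
\eta(G)=\frac3{2h}+O\Bigl(\frac{\log h}{h^2}\Bigr).
\]
\end{thm}

The underlying upper bound for $\Kl(t)$ has an explicit exponent for each $(r_1,\dots,r_m)$ (Corollary \ref{cor:upper}). The constant $3/2$ is special to the longest element. For the Weyl element of $\SL_n$ that produces hyper-Kloosterman sums \cite{Fri87}, square-root cancellation amounts to a saving of only $1/n$.

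One might guess from Theorem \ref{thm:main} that $\eta(G)=\ell/2H$. This is false, and in fact no formula in terms of the root system can hold.

\begin{thm}[Section \ref{sec:low}]\label{thm:low}
The optimal savings for the groups considered in \cite{CLYY26} are as follows. In each case \eqref{eq:saving} holds with $\eta=\eta(G)$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|cc|cc}
G&\SL_3&\Sp_4&\multicolumn{2}{c|}{\SL_4}&\multicolumn{2}{c}{G_2}\\
F&\text{any}&\text{any}&\sqrt{-2}\in F&\sqrt{-2}\notin F&\sqrt{21}\in F&\sqrt{21}\notin F\\ \hline
\eta(G)&1/3&11/42&11/40&17/60&17/96&3/16
\end{array}
\]
\end{thm}

The exponent for $\SL_3$ goes back to \cite{DF97}. All the entries are read off from the following map. Fix a character $\psi_F$ of $F$ that is trivial on $\CO$ but not on $\fp^{-1}$, and a nondegenerate invariant form on $\fg$. Then $\psi(\exp X)=\psi_F(\langle\xi,X\rangle)$ for a regular nilpotent element $\xi\in\bigoplus_i\fg_{-\alpha_i}$. Its centralizer $Z$ in the opposite unipotent group $\ov N$ is an affine space of dimension $m$.

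\begin{defn}[Pl\"ucker map]
Let $c_i$ be the Pl\"ucker coordinate on $G$ with $c_i(n_1\dot w_0tn_2)=\omega_i(t)$. The \emph{Pl\"ucker map} is $\bc=(c_1,\dots,c_m):Z\to F^m$. For $z\in Z$, we write $\mult(z)$ for the length at $z$ of the fibre of $\bc$ through $z$.
\end{defn}

\begin{example}\label{ex:SL3}
Let $G=\SL_3$ and $z=1+b_1\xi+b_2\xi^2$. Up to constant factors, $\bc(z)=(b_2,\,b_1^2-b_2)$. So $\mult(z)\le2$, with equality on the line $b_1=0$, where $c_1c_2=-b_2^2$. A point of multiplicity two replaces one of $\ell=3$ Gaussian integrals by a cubic one. Since $H=4$, Proposition \ref{prop:ranktwo} gives
\[
\eta(\SL_3)=\tfrac14\bigl(\tfrac12+\tfrac12+\tfrac13\bigr)=\tfrac13 .
\]
\end{example}

We also show that $\eta(\SL_n)\le\frac{\ell}{2H}-\frac1{2n(n+1)}$ for odd $n$ (Corollary \ref{cor:odd}). For these groups, Theorem \ref{thm:main} therefore gives the order of $\ell/2H-\eta(G)$ up to a factor $\log h$. We do not know whether this factor can be removed, and we do not determine $\eta(G)$ exactly beyond Theorem \ref{thm:low}. As in \cite{CLYY26,CCLY26}, and unlike \cite{BM24,Lin24}, the implied constant in \eqref{eq:saving} is allowed to depend on $F$.

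\subsubsection{The proof}

We write $\delta^{1/2}(t)\Kl(t)$ in terms of oscillatory integrals over an $\ell$-dimensional variety $X_t$. The phase is Rietsch's superpotential \cite{Rie08}, and the description of its critical points through $Z$ is known from her work and that of Peterson and Kostant \cite{Kos96}. We prove the statements that we need. The difficulty is that $X_t$ degenerates as $t$ varies, and different variables oscillate at different scales.

We treat one scale at a time, by alternating two operations.
\begin{itemize}
\item A dilation, related to the homogeneity used in \cite{CLYY26}, trades the size of $t$ for a large parameter in front of the phase. It spreads the critical points out to unit size.
\item Near such a point, the integral fibres over an integral of the same kind for a proper Levi subgroup. The Morse lemma removes the fibre variables, apart from a few degenerate ones, and changes the phase on the Levi subgroup by an analytic function.
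\end{itemize}
The next dilation makes this analytic function small, so the induction closes once arbitrary analytic perturbations are allowed. A graded computation in the Lie algebra of $Z$ shows that only $O(m\log m)$ of the $\ell$ variables are degenerate in total. For the lower bound, we isolate a single critical point by averaging over $t$.

The Levi descent refines the germ expansions of \cite{JY99,CCL26}. The chains of Levi subgroups that record the scales appear, in type $A$, in Judd's work on tropical critical points \cite{Jud18}. Degenerate critical points produce large values in a similar way in \cite{DF97} and, for real Whittaker functions, in \cite{BT20}.

\section{Pl\"ucker coordinates and critical points}

In \S\S\ref{sec:hom}--\ref{sec:defect} and \S\S\ref{sec:osc}--\ref{sec:levi}, $G$ may be any split reductive group. We fix algebraic homomorphisms $\chi:N\to F$ and $\chi':\ov N\to F$ that are nontrivial on the root subgroups of $\pm\alpha_i$ for all $i$. We write
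\[
\chi(\exp X)=\langle\xi,X\rangle,\qquad\chi'(\exp Y)=\langle\xi',Y\rangle,\qquad\xi\in\bigoplus_i\fg_{-\alpha_i},\quad\xi'\in\bigoplus_i\fg_{\alpha_i}.
\]
Grade $\fg$ by height. By Kostant \cite{Kos59,Kos63}, the centralizer of $\xi$ in $G$ is $Z_G\times Z$, where $Z_G$ is the centre. Moreover, $\fz=\operatorname{Lie}Z$ is graded, of dimension $m$, and its degrees are the negatives of the exponents.

All Levi subgroups are standard. For a Levi subgroup $L$, let $P=LU$ be the standard parabolic subgroup, $\delta_P$ its modulus character, and $w_L$ the longest Weyl element of $L$. Objects attached to $L$ and to the restrictions of $\chi,\chi'$ carry a subscript $L$.

\subsection{Homogeneity}\label{sec:hom}

Put $T=A\dot w_0$ and $S=NT=T\ov N$. The map $S\to\ov N\backslash G$ is an open immersion. Define functions on the open sets $\ov NS$ and $\ov NAN$ by
\[
\Theta(\ov nx)=\chi'(\ov n),\qquad\CW(\ov ntn)=\chi'(\ov n)+\chi(n).
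\]
For $t\in A$, let $X_t=S\cap\ov NtN$, a closed subset of $S$. The map $\ov ntn\mapsto n$ identifies $X_t$ with an open subset of $N$. We give $X_t$ the measure $dx=\delta^{1/2}(t)\,dn$.

Let $2\rho^\vee$ be the sum of the positive coroots. Then $\rho^\vee$ is a cocharacter of the adjoint group, and we define
\[
s\cdot g=(2\rho^\vee)(s)\,\Int\bigl(\rho^\vee(s)^{-1}\bigr)(g),\qquad s\in F^\times,\ g\in G.
\]

\begin{lem}\label{lem:hom}
For $y\in T$ and root subgroup parametrizations $X_{-\gamma}$, we have
\[
s\cdot\Bigl(y\prod_{\gamma\in\Phi^+}X_{-\gamma}(x_\gamma)\Bigr)=y\prod_{\gamma\in\Phi^+}X_{-\gamma}(s^{\hgt\gamma}x_\gamma).
\]
So the action on $S$ extends analytically to $s=0$, with $0\cdot x\in T$. For $s\ne0$, the map $x\mapsto s\cdot x$ is a measure-preserving bijection $X_t\to X_{s\cdot t}$, and $\CW(s\cdot x)=s^{-1}\CW(x)$.
\end{lem}

\begin{proof}
The first formula follows from $w_0\rho^\vee=-\rho^\vee$. Next,
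\[
s\cdot(\ov ntn)=\Int(\rho^\vee(s))(\ov n)\ (s\cdot t)\ \Int(\rho^\vee(s)^{-1})(n).
\]
Thus $\chi'(\ov n)$ and $\chi(n)$ are multiplied by $s^{-1}$, the measure $dn$ by $|s|^{-H}$, and $\delta^{1/2}(t)$ by $|s|^H$.
\end{proof}

Let $S^0\subset S$ be the set where all $x_\gamma\in\CO$. Put $S^k=\varpi^k\cdot S^0$ and $R=S^0\setminus S^1$. Then $S\setminus T$ is the disjoint union of the sets $\varpi^k\cdot R$ for $k\in\mathbb Z$, and $x\mapsto0\cdot x$ is proper on each $S^k$.

\subsection{Critical points}

For $x\in S$, put $\Gamma(x)=\xi-\Ad(x^{-1})\xi'\in\ov\fn$. Since $S=Bx$ and $\xi'$ is orthogonal to $\fb$, we have
\begin{equation}\label{eq:gradient}
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\bigl(\chi(\exp\epsilon X)-\Theta(x\exp\epsilon X)\bigr)=\langle\Gamma(x),X\rangle,\qquad X\in\fn.
\end{equation}
Let $\CC\subset S$ be the zero scheme of $\Gamma$. If $x\in\CC$, then $\CC=xZ_GZ$.

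\begin{lem}\label{lem:type}
\begin{enumerate}
\item Let $w$ be a Weyl element such that $w\alpha\in\Phi^+\cup(-\Delta)$ for all $\alpha\in\Delta$. Then $w=w_L$ for some $L$.
\item Every $x_0\in\CC$ can be written as $\ov n_0y_0u_0$ with $\ov n_0\in\ov N$, $y_0\in T_L$ and $u_0\in U$, for a unique $L$. Moreover $\chi(n)=\chi'(y_0ny_0^{-1})$ for $n\in N_L$.
\end{enumerate}
\end{lem}

We call $L$ the \emph{type} of $x_0$. As $S\cap\ov NT=T$, the type is $G$ if and only if $x_0\in T$.

\begin{proof}
(1) Let $I=\{\alpha\in\Delta:w\alpha<0\}$, let $L$ be the corresponding Levi subgroup, and put $I'=-wI\subset\Delta$. Then $ww_L$ maps $I$ to $I'$. For $\beta\in\Delta\setminus I$, the root $w\beta$ is positive and is not in the span of $I'$. It is congruent to $ww_L\beta$ modulo that span, so $ww_L\beta>0$. Hence $ww_L=1$.

(2) Write $x_0=\ov n\dot wn$. Then
\begin{equation}\label{eq:jacobi}
\Ad(\dot w)\Ad(n)\xi=\Ad(\ov n^{-1})\xi'\in\xi'+\ov\fb,\qquad\Ad(n)\xi\in\xi+\fb .
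\end{equation}
For each $\alpha\in\Delta$, the left side has a nonzero component in $\fg_{-w\alpha}$. So (1) applies, and $y_0=\dot w\in T_L$. Since $y_0N_L=\ov N_Ly_0$, we may take $n\in U$. Pairing \eqref{eq:jacobi} with $\Ad(y_0)X$ for $X\in\fn_L$ gives the last assertion.
\end{proof}

Fix such a point $x_0$. The map $S_L\times U\to\ov N\backslash G$ is also an open immersion. Hence a neighbourhood of $x_0$ in $S$ is parametrized by the points $x(y,u)\in S\cap\ov Nyu$, with $(y,u)$ near $(y_0,u_0)$. We have $x(y,u)\in X_t$ if and only if $y\in X_{L,t}$, and then
\begin{equation}\label{eq:chart}
\CW(x(y,u))=\CW_L(y)+V(y,u),\qquad dx=\delta_P^{1/2}(y)\,dy\,du,\qquad\delta_P(y)=\delta_P(t).
\end{equation}
Here $V(y,u)=\chi(u)-\Theta(yu)$ is analytic at $(y_0,u_0)$.

\begin{lem}\label{lem:critical}
Near $u_0$, the critical scheme of $V(y_0,\cdot)$ is the inverse image of $\CC$ under the immersion $u\mapsto x(y_0,u)$.
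\end{lem}

\begin{proof}
The function $n\mapsto\chi(n)-\Theta(y_0n)$, defined near $u_0$ in $N=N_LU$, is left $N_L$-invariant by Lemma \ref{lem:type}. So its partial derivatives generate the same ideal as those of $V(y_0,\cdot)$. By \eqref{eq:gradient}, its derivatives at $u$ along left-invariant vector fields are the coordinates of $\Gamma(x(y_0,u))$.
\end{proof}

\subsection{The defect}\label{sec:defect}

The \emph{defect} $d(x_0)$ is the corank of the Hessian of $V(y_0,\cdot)$ at $u_0$. The \emph{length} of $x_0$ is the length of the critical scheme at $u_0$.

\begin{prop}\label{prop:defect}
Let $x_0\in\CC$ have type $L$. If the root system is irreducible and $L\neq G$, then
\[
d(x_0)\le\dim(\fz\cap\ov\fu)-1.
\]
In general, $d(x_0)$ is at most the sum of these numbers over the simple factors not contained in $L$.
\end{prop}

\begin{proof}
Translate tangent vectors at $x_0$ to the identity on the left. The tangent space of $\ov Ny_0U$ becomes $\Ad(u_0^{-1})(\ov\fu+\fn)$, and that of $\CC$ becomes the centralizer of $\xi$. By Lemma \ref{lem:critical}, $d(x_0)$ is at most the dimension of
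\[
\mathfrak k=\{X\in\fz:\Ad(u_0)X\in\ov\fu+\fn\}.
\]
This space is a direct sum over the simple factors, and the factors contained in $L$ contribute zero. So we may assume that there is one factor and that $L\ne G$.

Let $\mathfrak k'=\{X\in\fz:\Ad(u_0)X\in\ov\fu+\fb\}$. The component of lowest degree of a nonzero $X\in\mathfrak k'$ is also that of $\Ad(u_0)X$, so it lies in $\fz\cap\ov\fu$. Hence $\dim\mathfrak k'\le\dim(\fz\cap\ov\fu)$.

Now take $X=\rho^\vee+\Ad(x_0^{-1})\rho^\vee$. Since $[\rho^\vee,\xi]=-\xi$ and $[\rho^\vee,\xi']=\xi'$, we have $X\in\fz$. Also
\[
\Ad(u_0)X\in\rho^\vee+w_L\rho^\vee+\ov\fu+\fn,\qquad\rho^\vee+w_L\rho^\vee=2(\rho^\vee-\rho_L^\vee)\ne0.
\]
Thus $X\in\mathfrak k'\setminus\mathfrak k$, and the bound follows.
\end{proof}

We define the \emph{total defect} $D_G$ by induction. It is zero for a torus and additive over the irreducible components of the root system. In the irreducible case,
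\[
D_G=\max_{L\ne G}\bigl(D_L+\dim(\fz\cap\ov\fu)-1\bigr).
\]
It depends only on the root system. By Proposition \ref{prop:defect},
\begin{equation}\label{eq:D}
D_L+d(x_0)\le D_G\qquad\text{for $x_0\in\CC$ of type $L$.}
\end{equation}

\begin{prop}\label{prop:D}
For an irreducible root system of rank $m$, we have $D_G\le\binom m2\le\ell-m$. Moreover,
\[
D_G\le\tfrac n2\log_2n\ \text{ in type }A_{n-1},\qquad D_G\le m+\tfrac m2\log_2m\ \text{ in types }B_m,\ C_m,\ D_m .
\]
\end{prop}

\begin{proof}
The first bound follows by induction from $\dim\fz=m$, and $\ell=mh/2\ge m(m+1)/2$.

For the others, note that $\fz\cap\ov\fu$ is the kernel of the projection $\fz\to\ov\fn_L$. In the standard representation, this projection sends $\xi^j$ to $\xi_L^j$.

In type $A_{n-1}$, let $L$ have blocks $n_1\ge n_2\ge\cdots$. The projection has rank $n_1-1$, so $\dim(\fz\cap\ov\fu)=n-n_1$. With $p_i=n_i/n$, the induction step reduces to
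\[
2(1-p_1)\le-\sum_ip_i\log_2p_i .
\]
If $p_1\le\frac12$, the right side is at least $-\log_2p_1\ge2(1-p_1)$. If $p_1\ge\frac12$, it is at least $-p_1\log_2p_1-(1-p_1)\log_2(1-p_1)$. This function is concave and agrees with $2(1-p_1)$ at $\frac12$ and $1$, so the inequality holds again.

In the other classical types, $L$ has general linear blocks $n_i$ and a factor of the same type as $G$, of rank $k=m-\sum n_i\geq 0$. The odd powers of $\xi$ lie in $\fz$, and at least $k-1$ odd powers of $\xi_L$ are nonzero. So $\dim(\fz\cap\ov\fu)-1\le m-k$. By induction, starting from $\binom k2\le k$ for $k\le3$, the contribution of $L$ is at most
\[
(m-k)+k+\tfrac k2\log_2k+\sum_i\tfrac{n_i}2\log_2n_i\le m+\tfrac m2\log_2m.\qedhere
\]
\end{proof}

\subsection{The Pl\"ucker map}\label{sec:plucker}

In the setting of the introduction, we take $\psi=\psi_F\circ\chi$ and $\chi'(\ov n)=\chi(\dot w_0\ov n\dot w_0^{-1})$. Then $\CC=\dot w_0^{-1}Z_GZ$. Translation by $Z_G$ preserves $\CW$ and the measures, so it is enough to study the points $\dot w_0^{-1}z$ with $z\in Z$.

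\begin{lem}\label{lem:plucker}
Let $x_0=\dot w_0^{-1}z$. The simple roots of its type $L$ are the $\alpha_i$ with $c_i(z)=0$. Near $u_0$, the critical scheme of $V(y_0,\cdot)$ is isomorphic to a closed subscheme of the fibre of $\bc$ through $z$, and to the whole fibre if $L=A$. In the latter case, $x_0$ has length $\mult(z)$ and $d(x_0)$ is the corank of $d\bc$ at $z$.
\end{lem}

\begin{proof}
We have $c_i(z)=c_i(\dot w_0y_0)$, which is nonzero exactly when $w_L\omega_i=\omega_i$. The functions $c_i(\dot w_0\,\cdot)$ are constant on $\ov Ny_0U$, and they cut out this set when $L=A$. Now apply Lemma \ref{lem:critical}.
\end{proof}

Let $G$ be $\SL_n$, $\Sp_4$ or $G_2$, and let $n$ be the dimension of the standard representation. There $\xi$ has a single Jordan block, so $\fz$ is spanned by the powers $\xi^e$ with $e$ an exponent. The $i$-th fundamental representation is generated by the highest vector of the $i$-th exterior power. Hence, up to nonzero constant factors, which we ignore,
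\begin{equation}\label{eq:toeplitz}
c_i(z)=\det(b_{n-i+j-k})_{1\le j,k\le i},\qquad z=\sum_{j\geq0}b_j\xi^j,
\end{equation}
where $b_0=1$ and $b_j=0$ for $j<0$.

\section{Stationary phase}

This section proves Theorem \ref{thm:main}. We write $\CS(Y)$ for the space of locally constant, compactly supported functions on $Y$.

\subsection{Oscillatory integrals}\label{sec:osc}

Let $\phi(u,\sigma)$ be an analytic function on an open subset of $F^n\times\Sigma$, where $\Sigma$ is an $F$-analytic manifold. We use four standard facts.

\begin{itemize}
\item[(O1)] Suppose that $d_u\phi\ne0$ on a compact set. There is a constant $C$ such that, for large $|\mu|$ and for $(u,\sigma)$ in that set, $\psi_F(\mu\phi(\cdot,\sigma))$ has integral zero over the ball of radius $C/|\mu|$ about $u$.

\item[(O2)] Suppose that $\phi(\cdot,\sigma_0)$ has a critical point of corank $d$ at $u_0$. There are local coordinates $(v,\theta,\sigma)$, with $v\in F^{n-d}$ and $\theta\in F^d$ vanishing at $(u_0,\sigma_0)$, in which $\phi=Q(v)+g(\theta,\sigma)$ for a nondegenerate quadratic form $Q$. For $\theta$ one may take any $d$ functions that vanish at the point and whose differentials are independent on the kernel of the Hessian.

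\item[(O3)] Let $Q$ be a nondegenerate quadratic form on $F^n$ and let $f\in\CS(F^n\times\Sigma)$. For large $|\mu|$ and all $\sigma$, we have $\int f(v,\sigma)\psi_F(\mu Q(v))\,dv=\gamma(\mu)|\mu|^{-n/2}f(0,\sigma)$, where $|\gamma(\mu)|$ is a positive constant.

\item[(O4)] Let $n=1$ and $f\in\CS(F\times\Sigma)$. If $\partial_u\phi,\dots,\partial_u^\nu\phi$ have no common zero on the support of $f$, then $\int f(u,\sigma)\psi_F(\mu\phi(u,\sigma))\,du\ll|\mu|^{-1/\nu}$, uniformly in $\mu\neq0$ and $\sigma$.
\end{itemize}

Here (O1) follows from Taylor's formula, (O2) is the Morse lemma with parameters, and (O3) is the evaluation of a Gaussian integral. Statement (O4) follows, by a finite partition of the support, from the van der Corput lemma of Cluckers \cite[Proposition 3.3]{Clu11}, whose constant is uniform over phases of bounded Gauss norm.

In (O2), the function $g(\theta,\sigma_0)-g(0,\sigma_0)$ vanishes to order at least $3$. If $d=1$, its order is one more than the length of the critical scheme. Jacobians of analytic coordinate changes have locally constant absolute value, and we absorb them into the test function.

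\subsection{Kloosterman integrals}

For $f\in\CS(G)$, put
\[
I(t,f)=\delta^{1/2}(t)\int_{\ov N\times N}f(\ov ntn)\,\psi_F\bigl(\chi'(\ov n)+\chi(n)\bigr)\,d\ov n\,dn .
\]
In the setting of \S\ref{sec:plucker}, $\delta^{1/2}(t)\Kl(t)$ is a positive constant times $I(t,1_{\dot w_0^{-1}K})$.

Define $\lambda_t\in X_*(A)$ by $|\omega(t)|=q^{-\langle\omega,\lambda_t\rangle}$ for $\omega\in X^*(A)$. For a Levi subgroup $M$, let $C_M$ be the real cone spanned by its simple coroots. If $\ov N_MtN_M$ meets a fixed compact subset of $M$, then $\lambda_t$ lies within bounded distance of $C_M$. Indeed, the $M$-dominant weights $\omega$ generate the dual cone, and for each of them $\ov ntn\mapsto\omega(t)$ extends to a regular function on $M$.

Every $\lambda\in C_G$ has a unique expression
\begin{equation}\label{eq:chain}
\lambda=\sum_jk_j\,2\rho^\vee_{M_j},\qquad k_j>0,\quad M_0\supsetneq M_1\supsetneq\cdots,\quad M_j\ne A .
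\end{equation}
Namely, $M_0$ is given by the support of $\lambda$, the number $k_0$ is maximal subject to $\lambda-2k_0\rho^\vee_{M_0}\in C_G$, and so on. Given numbers $a_M\geq0$ with $a_A=0$, put
\[
E(\lambda)=\sum_jk_ja_{M_j}.
\]
This function is linear on the cones of a barycentric subdivision of $C_G$, so it is Lipschitz. We extend it to $X_*(A)\otimes\mathbb R$ through the nearest-point projection onto $C_G$. Then
\begin{equation}\label{eq:E}
E(\lambda+2k\rho_M^\vee)=E(\lambda)+ka_M+O(1)
\end{equation}
for $k\ge0$ and $\lambda$ within bounded distance of $C_M$.

\begin{defn}
A point $x\in\CC_M\setminus T_M$ of type $L$ is \emph{admissible} if one of the following holds:
\begin{enumerate}
\item $a_M\le a_L+\frac12(\ell_M-\ell_L-d(x))$;
\item $L=A$, the point $x$ has length two, and $a_M\le\frac12\ell_M-\frac16$.
\end{enumerate}
\end{defn}

Let $\varphi$ be analytic on an open set $\CU\subset S_M\times\Sigma$, and let $f\in\CS(\CU)$. We consider
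\[
J_M(t,\mu,\sigma;f,\varphi)=\int_{X_{M,t}}f(x,\sigma)\,\psi_F\bigl(\mu\CW_M(x)+\mu\varphi(x,\sigma)\bigr)\,dx .
\]
We write $J_M(t,\mu;f)$ when $\varphi=0$ and there is no parameter.

\begin{defn}
The function $\varphi$ is \emph{good} at $(x_0,\sigma_0)$ if this point has a neighbourhood such that, for every $f$ supported in it,
\begin{equation}\label{eq:good}
J_M(t,\mu,\sigma;f,\varphi)\ll|\mu|^{-a_M}q^{-E(\lambda_t)}
\end{equation}
uniformly in $t$, $\sigma$ and $|\mu|\ge1$. We say that $M$ is \emph{good} if, for every $\Sigma$, every analytic germ at a point of $T_M\times\Sigma$ is good there.
\end{defn}

\begin{thm}\label{thm:reduction}
Suppose that, for each Levi subgroup $M\subseteq G$, all points of $\CC_M\setminus T_M$ are admissible. Then for every $f\in\CS(G)$,
\[
I(t,f)\ll q^{-E(\lambda_t)},\qquad t\in A.
\]
The same holds if some points of $\CC_G\setminus T_G$ are not admissible but the zero function is good at them.
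\end{thm}

\subsection{Reduction to Levi subgroups}\label{sec:levi}

In the next five lemmas we work in a fixed Levi subgroup $M\ne A$ and drop the subscript $M$. In particular, $P=LU$ now denotes a parabolic subgroup of $M$. For $f\in\CS(\ov NS_LU)$, the decomposition $N=N_LU$ gives
\begin{equation}\label{eq:IJ}
I(t,f)=J_L(t,1;f^L),\qquad f^L(y)=\delta_P^{1/2}(y)\int_{\ov N\times U}f(\ov nyu)\,\psi_F\bigl(\chi'(\ov n)+\chi(u)\bigr)\,d\ov n\,du .
\end{equation}
The first lemma is a form of the germ expansion in \cite{JY99,CCL26}.

\begin{lem}\label{lem:germ}
For each $L\subseteq M$ and $y\in T_L$, choose an open neighbourhood $\CU_y$ of $y$ in $S_L$. For $f\in\CS(M)$, the function $I(t,f)$ is a finite sum of functions $J_L(t,1;f_y)$ with $f_y\in\CS(\CU_y)$. If $f$ vanishes on $\ov NT$, only proper Levi subgroups are needed.
\end{lem}

\begin{proof}
Let $M^\circ$ be $M$ in the first case and $M\setminus\ov NT$ in the second. Let $\Omega\subset M^\circ$ be the union of the open sets $\ov N\CU_yN$, over the Levi subgroups in question.

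By Lemma \ref{lem:type}(1), each $\ov N\times N$-orbit in $M^\circ\setminus\Omega$ contains an element $\dot w$ such that, for some simple root $\alpha$, the root $-w\alpha$ is positive and not simple. For $n\in N_\alpha$ we have $\ov n=\dot wn^{-1}\dot w^{-1}\in\ov N$, $\ov n\dot wn=\dot w$ and $\chi'(\ov n)=0$. So the character of $\ov N\times N$ that defines $I$ is nontrivial on the stabilizer of $\dot w$, and the orbit carries no nonzero equivariant distribution. By \cite[Theorems 6.9 and 6.15]{BZ76}, a locally closed invariant set for an algebraic action carries no nonzero equivariant distribution if none of its orbits does. Hence the twisted coinvariants of $\CS(M^\circ\setminus\Omega)$ vanish.

The functionals $I(t,\cdot)$ factor through the twisted coinvariants, so we may assume that $f\in\CS(\Omega)$. Then $f$ is a finite sum of right $N$-translates of functions supported in sets $\ov N\CU_yU$, and \eqref{eq:IJ} applies.
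\end{proof}

\begin{lem}[Bounded frequencies]\label{lem:bounded}
Let $f$ be supported in $(S\setminus T)\times\Sigma$, and restrict $\mu$ to a range $1\le|\mu|\le C$.
\begin{enumerate}
\item If all proper Levi subgroups of $M$ are good, then \eqref{eq:good} holds in this range.
\item For $t$ in a compact set and $k$ large, $J(\varpi^k\cdot t,\mu,\sigma;f,\varphi)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:hom},
\[
J(t,\mu,\sigma;f,\varphi)=J(\mu^{-1}\cdot t,1;f_{\mu,\sigma}),\qquad f_{\mu,\sigma}(x)=f(\mu\cdot x,\sigma)\,\psi_F\bigl(\mu\varphi(\mu\cdot x,\sigma)\bigr).
\]
Only finitely many functions $f_{\mu,\sigma}\in\CS(S\setminus T)$ occur. Each is of the form $\tilde f^M$, where $\tilde f\in\CS(\ov NS)$ vanishes on $\ov NT$. So (1) follows from \eqref{eq:IJ} and Lemma \ref{lem:germ}. For (2), note that $\delta_P$ is bounded below on the support of $J_L(\cdot,1;f_y)$, while $\delta_P(\varpi^k\cdot t)\to0$ if $L\ne M$.
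\end{proof}

\begin{lem}[Non-critical points]\label{lem:noncritical}
Let $x_1\in S\setminus\CC$ and suppose that $\varphi(\cdot,\sigma_0)=0$. If $f$ is supported in a small enough neighbourhood of $(x_1,\sigma_0)$, there is a constant $C$ such that $J(t,\mu,\sigma;f,\varphi)=0$ for all $t$, $\sigma$ and $|\mu|>C$.
\end{lem}

\begin{proof}
View $S$ as an open subset of $\ov N\backslash M$, and write $x*n$ for the right action of $N$. The set $X_t$ is open in an orbit, and its measure is invariant. Also
\[
\CW(x*n)=\CW(x)+\chi(n)-\Theta(xn).
\]
Choose $X\in\fn$ with $\langle\Gamma(x_1),X\rangle\ne0$, and put $n_\epsilon=\exp\epsilon X$. The function
\[
\phi(\epsilon,x,\sigma)=\chi(n_\epsilon)-\Theta(xn_\epsilon)+\varphi(x*n_\epsilon,\sigma)
\]
is analytic near $(0,x_1,\sigma_0)$, and $\partial_\epsilon\phi\ne0$ there by \eqref{eq:gradient}. Take $e$ so large that $f$ is invariant under $n_\epsilon$ for $\epsilon\in\fp^e$. Replace $x$ by $x*n_\epsilon$ and average over $\fp^e$. The inner integral is $\int_{\fp^e}\psi_F(\mu\phi)\,d\epsilon$, which vanishes for large $|\mu|$ by (O1).
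\end{proof}

\begin{lem}[Descent]\label{lem:descent}
Assume that all proper Levi subgroups of $M$ are good. Let $x_1\in\CC\setminus T$ be admissible, and suppose that $\varphi(\cdot,\sigma_0)=0$. Then $\varphi$ is good at $(x_1,\sigma_0)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:bounded}, we may assume that $|\mu|$ is large. Let $x_1=\ov n_1y_1u_1$ have type $L$ and defect $d$. In the chart \eqref{eq:chart}, the phase is $\CW_L(y)+\phi(u,y,\sigma)$, where
\[
\phi(u,y,\sigma)=V(y,u)+\varphi(x(y,u),\sigma),\qquad\phi(\cdot,y_1,\sigma_0)=V(y_1,\cdot).
\]
By (O2) with parameters $(y,\sigma)$, we can write $\phi=Q(v)+g(y,\theta,\sigma)$ with $\theta\in F^d$. By (O3),
\[
J(t,\mu,\sigma;f,\varphi)=\gamma(\mu)|\mu|^{-(\ell_M-\ell_L-d)/2}\int J_L\bigl(t,\mu,(\theta,\sigma);\tilde f,g\bigr)\,d\theta,
\]
where $\tilde f$ is independent of $t$ and $\mu$ and is supported near $(y_1,0,\sigma_0)$. Since $y_1\in T_L$ and $L$ is good, the integrand is $\ll|\mu|^{-a_L}q^{-E(\lambda_t)}$. This settles the first case of admissibility.

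In the second case, $y=t$ stays in a compact set, $d=1$, and $\partial_\theta^3g\ne0$ near the point. By (O4), the integral over $\theta$ is $\ll|\mu|^{-1/3}$, as required.
\end{proof}

\begin{lem}[Dilation]\label{lem:dilation}
Assume that all proper Levi subgroups of $M$ are good. Let $\varphi$ be analytic near $(x_0,\sigma_0)\in T\times\Sigma$, and put
\[
\varphi'(x,s,\sigma)=s\,\varphi(s\cdot x,\sigma).
\]
If $\varphi'$ is good at $(x_1,0,\sigma_0)$ for every $x_1\in\CC\setminus T$ with $0\cdot x_1=x_0$, then $\varphi$ is good at $(x_0,\sigma_0)$.
\end{lem}

\begin{proof}
Note that $\varphi'(\cdot,0,\sigma_0)=0$. Consider the compact set of points $(x_1,0,\sigma_0)$ with $x_1\in R$ and $0\cdot x_1=x_0$. If $x_1\notin\CC$, choose a neighbourhood as in Lemma \ref{lem:noncritical}. If $x_1\in\CC$, choose a neighbourhood on which \eqref{eq:good} holds for $\varphi'$ and on which the function $\delta_P(y)$ in \eqref{eq:chart} is constant.

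By compactness, there are compact open neighbourhoods $T'$ of $x_0$ in $T$ and $\Sigma'$ of $\sigma_0$, and an integer $k_0\geq0$, such that the chosen neighbourhoods cover $\{x\in R:0\cdot x\in T'\}\times\fp^{k_0}\times\Sigma'$. Let $f$ be supported in $\{x\in S^{k_0}:0\cdot x\in T'\}\times\Sigma'$, and put
\[
f'(x,s,\sigma)=1_R(x)\,1_{\fp^{k_0}}(s)\,f(s\cdot x,\sigma).
\]
This function is locally constant with compact support. As $X_t$ does not meet $T$, Lemma \ref{lem:hom} gives
\begin{equation}\label{eq:shells}
J(t,\mu,\sigma;f,\varphi)=\sum_{k\ge k_0}J\bigl(\varpi^{-k}\cdot t,\ \mu\varpi^{-k},\ (\varpi^k,\sigma);\ f',\varphi'\bigr).
\end{equation}

Split $f'$ into finitely many pieces, each supported in $R\times F\times\Sigma$ and in one of the chosen neighbourhoods. A non-critical piece contributes only if $|\mu|q^k$ is bounded, and then \eqref{eq:good} holds for it by Lemma \ref{lem:bounded}. A critical piece satisfies \eqref{eq:good} by assumption. It contributes for at most one $k$, because $P\neq M$ and $\delta_P(\varpi^{-k}\cdot t)$ is prescribed. So \eqref{eq:shells} has a bounded number of nonzero terms. By \eqref{eq:E}, each of them is
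\[
\ll(|\mu|q^k)^{-a_M}q^{-E(\lambda_t-2k\rho_M^\vee)}\ll|\mu|^{-a_M}q^{-E(\lambda_t)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
The torus $A$ is good, since $X_{A,t}=\{t\}$. By Lemmas \ref{lem:descent} and \ref{lem:dilation} and induction, every proper Levi subgroup of $G$ is good. Now take $M=G$ and $\varphi=0$, so that $\varphi'=0$. For the zero function, parameters do not affect goodness, since a test function has only finitely many specializations. Under either hypothesis, the same two lemmas show that the zero function is good at every point of $T_G$. Lemma \ref{lem:germ} completes the proof.
\end{proof}

Since $\langle\rho,2\rho_M^\vee\rangle=H_M$, we have $E(\lambda)\ge\langle\rho,\lambda\rangle\min_{M\neq A}a_M/H_M$ on $C_G$. So whenever Theorem \ref{thm:reduction} applies,
\begin{equation}\label{eq:min}
\text{\eqref{eq:saving} holds with }\ \eta=\min_{M\ne A}\frac{a_M}{H_M}.
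\end{equation}
By \eqref{eq:D}, all points are admissible for $a_M=\frac12(\ell_M-D_M)$. This gives the following unconditional bound.

\begin{cor}\label{cor:upper}
If $\lambda_t\in C_G$ is written as in \eqref{eq:chain}, then
\[
|\Kl(t)|\ll q^{\sum_ir_i-\frac12\sum_jk_j(\ell_{M_j}-D_{M_j})}.
\]
Moreover, \eqref{eq:saving} holds with $\eta=\min_{M\ne A}(\ell_M-D_M)/2H_M$.
\end{cor}

\subsection{Lower bounds}

We return to the setting of the introduction.

\begin{thm}\label{thm:lower}
Let $z\in Z$ satisfy $c_i(z)\ne0$ for all $i$, and let $d$ be the corank of $d\bc$ at $z$. Put $\nu=1+\mult(z)$ if $d=1$ and $\mult(z)$ is finite, and $\nu=3$ otherwise. Then
\[
\eta(G)\le\frac1H\Bigl(\frac{\ell-d}2+\frac d\nu\Bigr).
\]
\end{thm}

\begin{proof}
Let $x_0=\dot w_0^{-1}z$, which lies in $X_{t_0}$ for some $t_0$. Let $\Omega$ be a compact neighbourhood of $t_0$ in $A$, and let $f=1_{\dot w_0^{-1}K}$. Since $\delta^{1/2}(\varpi^k\cdot t)\asymp q^{-kH}$ for $t\in\Omega$, it suffices to prove that
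\begin{equation}\label{eq:lower}
\max_{t\in\Omega}|I(\varpi^k\cdot t,f)|\gg q^{-k((\ell-d)/2+d/\nu)}\qquad\text{for large }k.
\end{equation}

\emph{Step 1: reduction to one scale.} The set $\ov NS^0$ is open and closed in $G$, being the inverse image of a compact open subset of $\ov B\backslash G$. Let $f_1$ be the restriction of $f$ to it. Then $f-f_1$ vanishes on $\ov NT$. As in Lemma \ref{lem:bounded}(2), it does not contribute for large $k$. By \eqref{eq:IJ}, we have $I(\cdot,f_1)=J(\cdot,1;f_1^G)$, and $f_1^G(\dot w_0^{-1})\ne0$ because $\psi$ is trivial on $N\cap K$.

Decompose $J(\varpi^k\cdot t,1;f_1^G)$ over the shells $\varpi^j\cdot R$, $j\geq0$, and into critical and non-critical pieces, as in \eqref{eq:shells}. A critical piece contributes only for bounded $|k-j|$. A non-critical piece contributes only for bounded $j$ by Lemma \ref{lem:noncritical}, and hence not at all for large $k$ by Lemma \ref{lem:bounded}(2). So, for a large integer $C$ and all large $k$,
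\[
I(\varpi^k\cdot t,f)=J(t,\varpi^{-k};f_0),\qquad f_0(x)=1_{S^{-C}\setminus S^C}(x)\,f_1^G(0\cdot x),\qquad t\in\Omega.
\]
As $0\cdot x_0=\dot w_0^{-1}$, we may assume that $f_0(x_0)\ne0$.

\emph{Step 2: averaging over $t$.} For $x=\ov nt_0n\in X_{t_0}$, write $\chi'(\ov n)=\sum_iP_i(x)$, where $P_i$ is the contribution of the root $-\alpha_i$. For $a\in A$ near $1$, the map $x\mapsto ax$ from $X_{t_0}$ to $X_{at_0}$ preserves $f_0$ and the measure, and
\[
\CW(ax)=\CW(x)+\sum_i\beta_iP_i(x),\qquad\beta_i=\alpha_i(a)^{-1}-1 .
\]
The $\beta_i$ are local coordinates on $A$. Let $e_i$ be integers with $k-e_i$ large. Multiply $J(at_0,\varpi^{-k};f_0)$ by $\psi_F(-\varpi^{-k}\sum\beta_iP_i(x_0))$ and average over $\beta_i\in\fp^{k-e_i}$. This shows that the left side of \eqref{eq:lower} is at least
\begin{equation}\label{eq:localized}
\Bigl|\int_{X_{t_0}}f_0(x)\,\psi_F\bigl(\varpi^{-k}\CW(x)\bigr)\prod_i1_{\fp^{e_i}}\bigl(P_i(x)-P_i(x_0)\bigr)\,dx\Bigr| .
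\end{equation}

\emph{Step 3: the $P_i$ separate critical points.} Let $x=\ov nt_0n$ be a point of $\CC\cap X_{t_0}$ with values in any $F$-algebra. Let $Y$ be the component of degree $-1$ of $\log\ov n$; it is determined by the $P_i(x)$. Comparing degrees in \eqref{eq:jacobi} gives
\[
\Ad(t_0n)\xi=\xi'+[\xi',Y]+\Ad(t_0)\xi .
\]
The centralizer of $\xi$ in $N$ is trivial, so the $P_i(x)$ determine $n$, and hence $x$. Thus $(P_i)_i$ is injective on the critical points of $\CW|_{X_{t_0}}$. Using dual numbers, we see that its differential is injective on the kernel of the Hessian at $x_0$.

\emph{Step 4: evaluation.} By Step 3, (O2) and Lemma \ref{lem:plucker}, there are a set $I$ of $d$ indices and coordinates $(v,\theta)$ on a compact open neighbourhood $\CU$ of $x_0$ in $X_{t_0}$ such that
\[
\theta=\bigl(P_i-P_i(x_0)\bigr)_{i\in I},\qquad\CW=\CW(x_0)+Q(v)+g(\theta),\qquad|g(\theta)|\ll|\theta|^\nu .
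\]
Choose $e$ so large that $|g(\theta)|\le|\varpi^{-e}\theta|^\nu$, and that $\CU$ contains every critical point in the support of $f_0$ with $P_i\equiv P_i(x_0)\bmod\fp^e$ for all $i$. Take $e_i=e+\lceil k/\nu\rceil$ for $i\in I$ and $e_i=e$ otherwise.

For large $k$, the cutoff in \eqref{eq:localized} is constant on the balls of (O1), so the complement of $\CU$ contributes zero. On $\CU$, the cutoff forces $\varpi^{-k}g(\theta)\in\CO$. By (O3), the expression \eqref{eq:localized} is then a positive constant times $q^{-k(\ell-d)/2-d\lceil k/\nu\rceil}$. This proves \eqref{eq:lower}.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A computation in the principal $\SL_2$ shows that $z=\exp\xi$ lies in $N\dot w_0AN$. So Theorem \ref{thm:lower} applies, and gives $\eta(G)\le\ell/2H$.

Conversely, Corollary \ref{cor:upper} and Proposition \ref{prop:D} give $\eta(G)>0$ and
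\[
\frac1{\eta(G)}\le\max_{M\ne A}\frac{2H_M}{\ell_M-D_M}.
\]
The numerator and denominator are additive, so we may restrict to $M$ with irreducible root system. Its Coxeter number satisfies $h_M\le h$. By Proposition \ref{prop:D}, the ratio $D_M/\ell_M$ is less than $1$ and is $O(h_M^{-1}\log h_M)$. By \eqref{eq:ratio},
\[
\frac{2H_M}{\ell_M-D_M}\le\frac23h_M+O(\log h_M)\le\frac{2H}\ell+O(\log h).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:odd}
For odd $n\geq3$, we have $\eta(\SL_n)\le\dfrac{3n-1}{2n(n+1)}$.
\end{cor}

\begin{proof}
In \eqref{eq:toeplitz}, take $b_j=0$ for all odd $j$. Sort the rows and columns by parity. Then $c_i$ becomes, up to sign, a product of two determinants $\det(b_{2(a+j-k)})_{j,k}$ with $a\ge0$. Each is a nonzero polynomial, as its diagonal term shows. So there is such a point $z$ with all $c_i(z)\ne0$.

Give $b_j$ weight $j$. Then $c_i$ has even weight $i(n-i)$, so $\partial c_i/\partial b_j$ vanishes at $z$ for odd $j$. Hence $d\ge(n-1)/2$. Now apply Theorem \ref{thm:lower}, with $\nu\ge3$, $\ell=n(n-1)/2$ and $H=(n^3-n)/6$.
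\end{proof}

\section{Lower rank cases}\label{sec:low}

We now prove Theorem \ref{thm:low}. In rank two, the upper and lower bounds meet directly.

\begin{prop}\label{prop:ranktwo}
Let $G$ have rank two, and suppose that $\mult(z)\le2$ at every $F$-point $z$ of $Z$ with $c_1(z)c_2(z)\ne0$. Put $a=\frac\ell2-\frac16$ if multiplicity two occurs at such a point, and $a=\frac\ell2$ otherwise. Then $\eta(G)=a/H$, and \eqref{eq:saving} holds with this exponent.
\end{prop}

\begin{proof}
Take $a_G=a$, and $a_M=\frac12$ for $M$ of semisimple rank one. For these $M$, all defects vanish by Proposition \ref{prop:defect}. If $x\in\CC_G$ has a type of rank one, then $\xi\notin\ov\fu$, so again $d(x)=0$. The points of type $A$ are admissible by Lemma \ref{lem:plucker}. As $a/H\le\frac12$, \eqref{eq:min} gives the bound, and Theorem \ref{thm:lower} shows that it is optimal.
\end{proof}

Together with Example \ref{ex:SL3}, this settles $\SL_3$.

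\subsection{\texorpdfstring{$\Sp_4$}{Sp4}}

Here $\ell=4$, $H=7$, and the exponents are $1$ and $3$. The points of $Z$ are $1+u\xi+\frac12u^2\xi^2+w\xi^3$, and \eqref{eq:toeplitz} gives
\[
\bc=\bigl(w,\ \tfrac14u^4-uw\bigr).
\]
A fibre is defined by $\frac14u^4-c_1u-c_2=0$. The multiplicity exceeds one exactly when $w=u^3$, and it exceeds two only at the identity. At $u=w=1$ we have $c_1c_2\ne0$. Therefore
\[
\eta(\Sp_4)=\frac{2-1/6}7=\frac{11}{42}.
\]

\subsection{\texorpdfstring{$\SL_4$}{SL4}}

Here $\ell=6$ and $H=10$. Put $a=\frac{11}4$ if $-2$ is a square in $F$, and $a=\frac{17}6$ otherwise. We shall show that $\eta(\SL_4)=a/10$.

\subsubsection{Preparation}

Write $z=\exp\bigl(z_1\xi+z_2\xi^2+(z_3-\frac16z_1^3)\xi^3\bigr)$ and $\beta=z_1z_2$. By \eqref{eq:toeplitz},
\[
c_1=z_3+\beta,\qquad c_2=z_2^2+\tfrac14z_1^4-z_1z_3,\qquad c_3=z_3-\beta .
\]
We use $(\beta,c_2,z_3)$ as linear coordinates on the target of $\bc$. The Jacobian is then $2z_2^2-z_1^4+z_1z_3$. For $z\ne1$ there are three cases.

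\begin{enumerate}
\item[(i)] If $z_1=0$ and $z_2\ne0$, then $\mult(z)=1$.

\item[(ii)] If $z_1=z_2=0$, then $z_3\ne0$ and the type is given by $\{\alpha_2\}$. Near $z$, the equation for $c_2$ is solved by $z_1=\Psi(z_2^2-c_2,z_3)$, where $\Psi(X,z_3)=X/z_3+O(X^4)$. So the graph of $\bc$ is the smooth hypersurface
\begin{equation}\label{eq:cusp}
\Lambda(z_2,\bc):=z_2\Psi(z_2^2-c_2,z_3)-\beta=0,
\end{equation}
and $\mult(z)=3$.

\item[(iii)] If $z_1\ne0$, then $\mult(z)$ is the multiplicity of $z_1$ as a root of $\Pi(X)=X^6-4z_3X^3-4c_2X^2+4\beta^2$. We have $(\Pi'/X)'=24X^3-12z_3$. So $\mult(z)\le3$, with equality exactly when $z_3=2z_1^3$ and the Jacobian vanishes. The last condition then reads $2z_2^2=-z_1^4$. Such $F$-points exist if and only if $-2$ is a square, and they satisfy $c_1c_3=\frac92z_1^6$ and $c_2=-\frac94z_1^4$.
\end{enumerate}

In all cases the fibre is locally contained in a smooth curve, so the defect is at most one. The point $(1,0,1)$ has multiplicity two and $c_1c_2c_3\neq0$. Theorem \ref{thm:lower}, applied to this point or to a triple point from (iii), gives $\eta(\SL_4)\le a/10$.

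The triple points in (ii) are defined over every $F$. The next lemma will show that they do not affect the exponent. Primes denote derivatives in $\theta$.

\begin{lem}[Cusp estimate]\label{lem:cusp}
Let $g(\theta,\sigma)$ be analytic near $(0,\sigma_0)\in F\times\Sigma$, and suppose that $g'(\cdot,\sigma_0)$ vanishes to order exactly three at $0$. Let $\tau(\sigma)$ lie in the ideal $(g',g'',g''')$. For $f$ supported near $(0,\sigma_0)$ and $\mu\tau(\sigma)\ne0$,
\[
\int f(\theta,\sigma)\psi_F(\mu g(\theta,\sigma))\,d\theta\ll|\mu|^{-1/3}|\tau(\sigma)|^{-1/6}.
\]
\end{lem}

\begin{proof}
Translate $\theta$ by the zero of $g'''(\cdot,\sigma)$. Then
\[
g=g_0+g_1\theta+g_2\theta^2+\theta^4\epsilon(\theta,\sigma),
\]
where $\epsilon$ is a unit and $g_1,g_2$ vanish at $\sigma_0$. Evaluating at $\theta=0$ gives $|\tau|\ll\max(|g_1|,|g_2|)$. Let $k$ be the largest integer with $g_1\in\fp^{3k}$ and $g_2\in\fp^{2k}$. For a large fixed $j_0$, we may assume that $\theta\in\fp^{j_0}$ and $k\ge j_0$ on the support of $f$. Then $|\tau|\ll q^{-2k}$.

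Split $\fp^{j_0}$ into the sets $\varpi^j\CO^\times$ for $j_0\le j<k$, and $\varpi^j\CO$ for $j=k$. On each of these, put $s=\varpi^j$ and $\theta=sx$. We obtain
\[
g-g_0=s^4\bigl(y_1x+y_2x^2+x^4\epsilon(sx,\sigma)\bigr),\qquad(x,y_1,y_2)\in\CO^3\setminus(\fp\times\fp^3\times\fp^2).
\]
When $s=0$, the first three derivatives in $x$ of the bracket have no common zero on this compact set. The same therefore holds for $s\in\fp^{j_0}$. By (O4) with parameters $(y_1,y_2,s,\sigma)$, the $j$-th piece is $\ll q^{-j}|\mu s^4|^{-1/3}=|\mu|^{-1/3}q^{j/3}$. Summing over $j\le k$ proves the lemma.
\end{proof}

\subsubsection{Estimation}

Index the Levi subgroups by their simple roots, and take
\[
a_{\{1\}}=a_{\{3\}}=\tfrac12,\qquad a_{\{2\}}=\tfrac13,\qquad a_{\{1,3\}}=1,\qquad a_{\{1,2\}}=a_{\{2,3\}}=\tfrac43,\qquad a_G=a .
\]
The minimum of $a_M/H_M$ is $a/10$. So it remains to check the hypothesis of Theorem \ref{thm:reduction}.

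Let $M$ be a proper Levi subgroup. By Proposition \ref{prop:defect}, a nonzero defect occurs only if $M$ has root system $A_2$ and the point has type $A$. Lengths may be computed over an algebraic closure. There $M=Z_M\cdot\SL_3$, and all pairs $(\chi,\chi')$ are equivalent under $A\times A$. So the length is two by Example \ref{ex:SL3}. It follows that all points of $\CC_M\setminus T_M$ are admissible.

Now let $x_0=\dot w_0^{-1}z$ with $z\ne1$, of type $L$. Since $a_L+\frac12(6-\ell_L)\ge\frac{17}6\geq a$, the point is admissible if its defect is zero. This covers the types of rank two. Indeed, for $\{1,2\}$ and $\{2,3\}$ we have $\dim(\fz\cap\ov\fu)=1$, and for $\{1,3\}$ we have $z_3=z_1z_2=0$, so the Jacobian is nonzero. In the remaining cases $d(x_0)=1$, and we show that the zero function is good at $x_0$. By Lemma \ref{lem:bounded}, we may take $|\mu|$ large.

If $L=A$, then (O2)--(O4) give $J(t,\mu;f)\ll|\mu|^{-5/2-1/(1+\mult(z))}\le|\mu|^{-a}$, by (iii). Here $t$ stays in a compact set, so this is \eqref{eq:good}.

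Let $L$ have the single simple root $\alpha_i$. The points of $S_L$ are
\[
y=t'\begin{pmatrix}\tau&\zeta\\-\zeta^{-1}&0\end{pmatrix},\qquad t'\in\prod_{j\ne i}\alpha_j^\vee(F^\times),
\]
with the matrix in the $\SL_2$ of $\alpha_i$. For $\tau\ne0$, this point lies in $X_{L,t}$ with $t=t'\alpha_i^\vee(\tau)$. So we may identify $(t',\tau)$ with $\bc$, where $c_i=\tau$. By \eqref{eq:chart}, $(\bc,\zeta,u)$ are coordinates on $S$ near $x_0$, the measure on $X_t$ is a constant times $d\zeta\,du$, and
\[
\tau\CW=\kappa\zeta+\kappa'\zeta^{-1}+\tau V(y,u).
\]
Here $\kappa$ and $\kappa'$ are nonzero and depend only on $t'$. The identity in Lemma \ref{lem:type}(2) says that $\kappa\zeta^2=\kappa'$ at $y_0$. So for $\tau=0$ there is a nondegenerate critical point in $\zeta$.

Apply (O2) to $\tau\CW$ in the variable $\zeta$. The critical value has the form $V_0(t')+\tau V_1(\bc,u)$, and differentiating in $\tau$ gives $V_1(\bc(z),u)=V(y_0,u)$. Apply (O2) again, to $V_1$ in the variable $u$. We obtain coordinates $(\bc,v_0,v,\theta)$, with $v_0,\theta\in F$ and $v\in F^4$, in which
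\[
\CW=\tau^{-1}\bigl(V_0(t')+Q_0(v_0)\bigr)+Q(v)+g(\theta,\bc).
\]
By (O3),
\begin{equation}\label{eq:rankone}
J(t,\mu;f)\ll|\tau|^{1/2}|\mu|^{-5/2}\Bigl|\int\tilde f(\theta,\bc)\psi_F(\mu g(\theta,\bc))\,d\theta\Bigr|,\qquad q^{-E(\lambda_t)}\asymp|\tau|^{a_L}.
\end{equation}
If $\mult(z)=2$, the integral is $\ll|\mu|^{-1/3}$ by (O4), which gives \eqref{eq:good}.

Otherwise we are in case (ii). The points of $\CC$ with $\tau\ne0$ are dense in $\CC$ and are critical for $\CW|_{X_t}$. So $v_0$, $v$ and $g'$ vanish on $\CC$, and $\CC$ is a smooth hypersurface in the $(\theta,\bc)$-space. Extend the function $z_2$ from $\CC$ to this space. The kernel of $d\bc$ on $\CC$ at $x_0$ is the $z_2$-direction, so $\partial z_2/\partial\theta\ne0$, and we may take $\theta=z_2$.

Then $g'$ is divisible by the function $\Lambda$ in \eqref{eq:cusp}. On the line $\bc=\bc(z)$, the order of $\Lambda$ is three, and that of $g'$ is at most three by Lemma \ref{lem:plucker}. So the quotient is a unit. The functions $\Lambda,\Lambda',\Lambda''$ lie in the ideal $(\beta,c_2,\theta)$, and modulo its square they are $-\beta$, $-c_2/z_3$ and $6\theta/z_3$. Hence
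\[
\tau=c_2\in(\Lambda,\Lambda',\Lambda'')=(g',g'',g''').
\]
By Lemma \ref{lem:cusp} and \eqref{eq:rankone}, we get $J(t,\mu;f)\ll|\mu|^{-17/6}|\tau|^{1/3}$. This is \eqref{eq:good}, as $a_{\{2\}}=\frac13$.

Theorem \ref{thm:reduction} therefore applies. We conclude that $\eta(\SL_4)$ is $11/40$ if $-2$ is a square in $F$, and $17/60$ otherwise.

\subsection{\texorpdfstring{$G_2$}{G2}}

Here $\ell=6$, $H=16$, and the exponents are $1$ and $5$. Let $\alpha_1$ be the short simple root, so that $2\rho^\vee=6\alpha_1^\vee+10\alpha_2^\vee$. In the $7$-dimensional representation, write
\[
z=\exp\Bigl(u\xi+\frac{w-u^5}{720}\,\xi^5\Bigr).
\]
Then $b_4=u^4/24$, $b_5=(5u^5+w)/720$ and $b_6=uw/720$. By \eqref{eq:toeplitz}, up to constant factors,
\[
\bc=\bigl(uw,\ w^2-20u^5w+25u^{10}\bigr).
\]
Where $c_1\ne0$, we substitute $w=c_1/u$. The fibre is then a level set of
\[
\Pi(u)=c_1^2u^{-2}-20c_1u^4+25u^{10},\qquad\Pi'(u)=2u^{-3}\bigl(125u^{12}-40c_1u^6-c_1^2\bigr).
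\]
The last factor is a quadratic in $u^6$ with discriminant $2100c_1^2$ and nonzero constant term. So $\Pi'$ has simple roots, and $\mult(z)\le2$. Equality holds exactly when
\[
w=(-20\pm5\sqrt{21})\,u^5 .
\]
At such a point $c_2=(150u^5-60w)u^5\ne0$. Hence multiplicity two occurs at an $F$-point with $c_1c_2\neq0$ if and only if $21$ is a square in $F$.

\begin{thm}
Let $G=G_2$. If $21$ is a square in $F$, then $\eta(G)=17/96$; otherwise $\eta(G)=3/16$. Put $\vartheta=31/6$ in the first case and $\vartheta=5$ in the second. Then, for $r_1,r_2\ge0$,
\[
|\Kl(t)|\ll q^{\frac12(r_1+r_2)+\vartheta\min\{r_1/6,\ r_2/10\}},
\]
and $\vartheta$ cannot be decreased.
\end{thm}

\begin{proof}
Proposition \ref{prop:ranktwo} applies with $a=17/6$ or $a=3$, respectively. With $k=\min\{r_1/6,r_2/10\}$, the numbers $a_M$ used in its proof give $E(\lambda_t)=ka+\frac12(r_1+r_2-16k)$. So Theorem \ref{thm:reduction} gives the bound with $\vartheta=8-a$. By \eqref{eq:lower}, this value is optimal.
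\end{proof}

This completes the proof of Theorem \ref{thm:low}.

\begin{thebibliography}{CCLY26}

\bibitem[BZ76]{BZ76} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $\GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976), no.~3, 1--68.

\bibitem[BM24]{BM24} V. Blomer and S. H. Man, \emph{Bounds for Kloosterman sums on $\GL(n)$}, Math. Ann. \textbf{390} (2024), 1171--1200.

\bibitem[BT20]{BT20} F. Brumley and N. Templier, \emph{Large values of cusp forms on $\GL_n$}, Selecta Math. \textbf{26} (2020).

\bibitem[CCL26]{CCL26} L. Cai, J. Chai and Y. Liu, \emph{Bessel distributions and Kloosterman sums}, arXiv:2606.29852.

\bibitem[CCLY26]{CCLY26} L. Cai, J. Chai, Y. Liu and M. Yang, \emph{Kloosterman sums and Pl\"ucker height zeta functions}, arXiv:2610.41332.

\bibitem[CLYY26]{CLYY26} L. Cai, H. Liu, M. Yang and W. Yang, \emph{Stevens' approach to Kloosterman sums on split groups}, arXiv:2610.24399.

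\bibitem[Clu11]{Clu11} R. Cluckers, \emph{Analytic van der Corput lemma for $p$-adic and $\mathbf F_q((t))$ oscillatory integrals, singular Fourier transforms, and restriction theorems}, Expo. Math. \textbf{29} (2011), 371--386.

\bibitem[DF97]{DF97} R. D\k{a}browski and B. Fisher, \emph{A stationary phase formula for exponential sums over $\mathbb Z/p^m\mathbb Z$ and applications to $\GL(3)$-Kloosterman sums}, Acta Arith. \textbf{80} (1997), 1--48.

\bibitem[DR98]{DR98} R. D\k{a}browski and M. Reeder, \emph{Kloosterman sets in reductive groups}, J. Number Theory \textbf{73} (1998), 228--255.

\bibitem[Fri87]{Fri87} S. Friedberg, \emph{Poincar\'e series for $\GL(n)$: Fourier expansion, Kloosterman sums, and algebreo-geometric estimates}, Math. Z. \textbf{196} (1987), 165--188.

\bibitem[JY99]{JY99} H. Jacquet and Y. Ye, \emph{Germs of Kloosterman integrals for $\GL(3)$}, Trans. Amer. Math. Soc. \textbf{351} (1999), 1227--1255.

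\bibitem[Jud18]{Jud18} J. Judd, \emph{Tropical critical points of the superpotential of a flag variety}, J. Algebra \textbf{497} (2018); arXiv:1606.06883.

\bibitem[Kos59]{Kos59} B. Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. \textbf{81} (1959), 973--1032.

\bibitem[Kos63]{Kos63} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. \textbf{85} (1963), 327--404.

\bibitem[Kos96]{Kos96} B. Kostant, \emph{Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$}, Selecta Math. \textbf{2} (1996), 43--91.

\bibitem[Lin24]{Lin24} J. Linn, \emph{Bounds for Kloosterman sums for $\GL_n$}, arXiv:2412.04976.

\bibitem[Man22]{Man22} S. H. Man, \emph{Symplectic Kloosterman sums and Poincar\'e series}, Ramanujan J. \textbf{57} (2022); arXiv:2006.03036.

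\bibitem[Rie08]{Rie08} K. Rietsch, \emph{A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$}, Adv. Math. \textbf{217} (2008), 2401--2442.

\bibitem[Ste87]{Ste87} G. Stevens, \emph{Poincar\'e series on $\GL(r)$ and Kloostermann sums}, Math. Ann. \textbf{277} (1987), 25--51.

\end{thebibliography}

\end{document}
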